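\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\CPb}{\overline{\mathbb{CP}}{}^{2}}
\newcommand{\CP}{{\mathbb{CP}}{}^{2}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\title[Canonically polarized symplectic 4-manifolds]{Canonically polarized symplectic 4-manifolds are unbounded}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Call a symplectic $4$-manifold canonically polarized if its symplectic class equals its canonical class. We construct infinitely many simply-connected canonically polarized symplectic $4$-manifolds that are all homeomorphic and no two of which are deformation equivalent. So the boundedness theorem for surfaces of general type has no symplectic analogue, even when the fundamental group is trivial.
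\end{abstract}

\maketitle

\section{Introduction}

We write $K_X$ for the canonical class of a closed symplectic $4$-manifold $(X,\omega)$, and we identify $H_2$ with $H^2$ by Poincar\'e duality. We call $(X,\omega)$ \emph{canonically polarized} if $[\omega]=K_X$ in $H^2(X;\R)$. Two symplectic manifolds are \emph{deformation equivalent} if, after a diffeomorphism, their forms are joined by a path of symplectic forms. The cohomology class may vary along the path. The next two paragraphs recall what is known about the number of deformation classes in one homeomorphism type.

Minimal complex surfaces of general type with given Chern numbers form finitely many families \cite{Gi}. Each family determines a canonically polarized symplectic manifold \cite{Ca}. So algebraic geometry contributes only finitely many such manifolds to each homeomorphism type. Without the polarization, symplectic finiteness fails. Gompf's sums \cite{Go} and the knot surgery of Fintushel and Stern \cite{FS1} give infinite simply-connected families, which are separated by their Seiberg--Witten invariants. This happens even for small manifolds. Akhmedov and Park \cite{AP} constructed an exotic symplectic $3\CP\#5\CPb$, and Baldridge and Kirk \cite{BK} constructed one that contains the tori needed for knot surgery. These infinite families come from surgery on a symplectic torus $T$ of square zero. Such a torus has $K_X\cdot T=0$, so it cannot lie in a canonically polarized manifold. This raises the question whether tori are the only cause of unboundedness.

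Luttinger surgery \cite{ADK} needs only a Lagrangian torus, and it can preserve the polarization. Manifolds obtained in this way can often be separated by their fundamental groups. In the simply-connected case, the closest work known to us is \cite{FS2}. There Fintushel and Stern built large families with a single basic class up to sign, whose members the Seiberg--Witten invariants cannot separate. The inequivalent symplectic forms on one $4$-manifold found by McMullen and Taubes \cite{MT} are separated by their canonical classes, and that method separates only finitely many forms. The infinitely many non-isotopic forms of Lin, Wu, Xie and Zhang \cite{LWXZ} are all related by diffeomorphisms.

We show that tori are not the only cause.

\begin{thm}\label{thm:main}
There are positive integers $m$ and $n$, and an infinite family of closed simply-connected irreducible symplectic $4$-manifolds, such that
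\begin{enumerate}
\item every member is canonically polarized;
\item every member is homeomorphic to $m\CP\#n\CPb$;
\item no two members are deformation equivalent.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:main}
At least one of the following holds.
\begin{enumerate}
\item Infinitely many smooth structures on $m\CP\#n\CPb$ carry canonically polarized symplectic forms.
\item Some closed simply-connected smooth $4$-manifold carries infinitely many symplectic forms that have the same cohomology class and the same canonical class, and no two of which are deformation equivalent.
\end{enumerate}
\end{cor}

We separate our manifolds by counting pseudoholomorphic curves as Taubes does \cite{Ta2}, while recording the fundamental group of the complement of each curve. The main difficulty is to know all the curves in some homology class. We arrange this by taking a double cover branched along a \emph{Lagrangian} surface. The symplectic form of the base pulls back to a closed form that degenerates exactly along the ramification surface, and this form excludes every other curve in the class of that surface. The argument adapts the localization of Lee and Parker \cite{LP}, who used a holomorphic $2$-form on a K\"ahler surface. The idea of changing the complement of a fixed surface by Luttinger surgery comes from \cite{ADK}.

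The theorem has two limitations. First, we do not determine the diffeomorphism types of our examples, so we cannot say which alternative of Corollary~\ref{cor:main} holds. The second alternative would settle the uniqueness question for closed $4$-manifolds that is discussed in \cite{Ii}. Second, our examples are large, and the method needs $b_2^+>1$. It says nothing about the exotic $\CP\#3\CPb$ of \cite{AP}.

Section~\ref{sec:def} defines the invariant and Section~\ref{sec:blocks} describes three building blocks. In Section~\ref{sec:Y} we assemble them into canonically polarized manifolds $Y_k$, each containing a Lagrangian surface. In Section~\ref{sec:X} we study the branched double covers $X_k$ and prove the theorem. The fundamental group computations are collected in Section~\ref{sec:appendix}.

\section{Counting curves by their complements}
\label{sec:def}

Let $J$ be an almost complex structure tamed by $\omega$. We use Gromov compactness and the following standard facts (cf.\ \cite{We}). A simple connected $J$-curve of genus $h$ in the class $D$ has index $2(h-1)-2K_X\cdot D$. It satisfies
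\begin{equation}\label{eq:adj}
2h-2\leq D^2+K_X\cdot D,
\end{equation}
with equality exactly when it is embedded. Distinct simple curves that meet have positive intersection number. For a generic $J$, and along a generic path of tame structures, every simple curve has index at least $-1$. Since the index is even, it is then nonnegative.

Fix an integer $c>0$, and let $A\in H_2(X;\Z)$ satisfy
\begin{equation}\label{eq:A}
A^2=K_X\cdot A=c .
\end{equation}
An embedded connected curve in the class $A$ has genus $c+1$ and index zero.

\begin{defn}
Let $G$ be a group and let $J$ be generic. Let $n(A,G)\in\Z/2$ be the number of embedded connected $J$-curves $C$ in the class $A$ with $\pi_1(X\setminus C)\cong G$. Let $\mathcal G_c(X,\omega)$ be the set of isomorphism classes of groups $G$ such that $n(A,G)=1$ for some $A$ satisfying (\ref{eq:A}).
\end{defn}

\begin{lem}\label{lem:inv}
Suppose that $\omega$ is joined by a path of symplectic forms to a canonically polarized form. Then $n(A,G)$ is well defined. The set $\mathcal G_c(X,\omega)$ is finite and depends only on the deformation equivalence class of $(X,\omega)$.
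\end{lem}

\begin{proof}
No form in the deformation class admits a symplectic sphere of square $-1$. Indeed, the class $E$ of such a sphere has a pseudoholomorphic representative throughout the deformation \cite{Mc}. For the canonically polarized form, that representative would have area $K_X\cdot E=-1$.

Take a path $\omega_t$ in the deformation class, and a generic path $J_t$ of tame structures with generic ends. Consider a Gromov limit of embedded $J_t$-curves in the class $A$. Write $A=\sum m_iD_i$, where the $D_i$ are the classes of the distinct simple curves in its image and $m_i\geq1$.

Each of these curves has nonnegative index, so (\ref{eq:adj}) gives $D_i^2-K_X\cdot D_i\geq0$. It also gives $D_i^2\geq h_i-1$, where $h_i$ is the genus. If $D_i^2=-1$, the curve is an embedded sphere, which we have excluded. So $D_i^2\geq 0$, and all terms on the right side of
\[
0=A^2-K_X\cdot A=\sum_i m_i(D_i^2-K_X\cdot D_i)+\sum_i(m_i^2-m_i)D_i^2+\sum_{i\neq j}m_im_j\,D_i\cdot D_j
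\]
are nonnegative. Hence they all vanish. The image is connected, so it consists of a single simple curve. Since $A^2>0$, its multiplicity is one. Its index is nonnegative, so its genus is at least $c+1$. By (\ref{eq:adj}), it is embedded of genus $c+1$. The limit therefore has no constant components, and the convergence is smooth.

It follows that the pairs $(t,C)$, with $C$ an embedded connected $J_t$-curve in the class $A$, form a compact $1$-manifold whose boundary lies over the ends of the path. Along each component, $C$ moves by a smooth isotopy, so $\pi_1(X\setminus C)$ is constant. This proves that $n(A,G)$ is well defined and invariant.

For finiteness, use the canonically polarized form. All the curves being counted then have area $c$ and genus $c+1$. By Gromov compactness, they lie in finitely many classes, and each class contains finitely many of them.
\end{proof}

\begin{lem}\label{lem:compute}
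In the setting of Lemma~\ref{lem:inv}, suppose that for some tame $J$ the only stable curve of genus $c+1$ in the class $A$ is a regular embedded curve $C$. Then $\pi_1(X\setminus C)\in\mathcal G_c(X,\omega)$.
\end{lem}

\begin{proof}
By Gromov compactness and the implicit function theorem, a generic structure near $J$ has exactly one such curve, and it is isotopic to $C$.
\end{proof}

\section{Building blocks}
\label{sec:blocks}

The first block is a Kummer surface. Let $\mathcal E=\mathbb C/\Z[i]$. Let $V$ be the minimal resolution of $(\mathcal E\times\mathcal E)/\pm1$, with coordinates $z_j=x_j+iy_j$ on the two factors. The form $dz_1\wedge dz_2$ induces a nowhere vanishing holomorphic $2$-form on $V$. We give $V$ the symplectic form equal to its real part,
\[
dx_1\wedge dx_2-dy_1\wedge dy_2 .
\]
Complex curves in $V$ are Lagrangian for this form. The image $T$ of $\{y_1=y_2=1/4\}$ is an embedded symplectic torus of square zero.

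Let $P=\mathcal E/\pm1\cong\mathbb{CP}^1$. The natural map $p:V\to P\times P$ has degree two and is branched along eight lines. The circle $\{y=1/4\}$ projects to an embedded circle $a\subset P$. It cuts $P$ into two disks $P_0$ and $P_1$, where $P_0$ contains the image of $0$. The circle $\{x=0\}$ projects to an arc $b\subset P$. Choose distinct points
\[
u_1,u_2\in P_0,\qquad u_3,u_4\in P_1,\qquad v_1,\dots,v_4\in P_1,
\]
away from $a$, $b$ and the four branch points of $\mathcal E\to P$. Take a generic curve of bidegree $(4,4)$ very close to the grid
\[
\bigcup_i\,(\{u_i\}\times P)\ \cup\ \bigcup_j\,(P\times\{v_j\}),
\]
and let $\Lambda\subset V$ be its preimage. Then $\Lambda$ is a smooth connected complex curve with $\Lambda^2=64$. It is a Lagrangian surface of genus $33$. It misses $T$, because $p(T)=a\times a$ misses the grid. Let $\mu$ denote a meridian of $\Lambda$.

\begin{lem}\label{lem:V}
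We have $\pi_1(V\setminus(\Lambda\cup T))=\langle\mu\mid\mu^4=1\rangle$. In this group the meridian of $T$ is trivial. Push-offs of the $x_1$-circle and the $x_2$-circle of $T$ represent $\mu^2$ and $1$, respectively.
\end{lem}

The proof is given in Section~\ref{sec:appendix}.

The second block is a family of fibered knots. Let $\mathcal K_0$ be the connected sum of a trefoil and the figure-eight knot, with fiber $F$ and monodromy $\phi_0$. The fiber of the trefoil is a plumbing of two Hopf bands of the same sign. The fiber of the figure-eight knot is a plumbing of two Hopf bands of opposite signs. So we can choose cores $\gamma_1$ and $\gamma_2$ of Hopf bands, one in each summand, with opposite framings. Let $\gamma\subset F$ be their band sum along an arc that crosses the decomposing sphere once.

The curve $\gamma$ is unknotted and its surface framing is zero. By \cite{St}, twisting $k$ times along $\gamma$ gives a fibered knot $\mathcal K_k\subset S^3$. Its monodromy is $\phi_k=\tau_\gamma^k\phi_0$, where $\tau_\gamma$ is the Dehn twist. Let $M_k$ be the $0$-surgery on $\mathcal K_k$.

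Give $S^1\times M_k$ a Thurston symplectic form \cite{Th}, for which the product of $S^1$ with a meridian of $\mathcal K_k$ is a symplectic torus. Form the symplectic sum \cite{Go} with $V$ along this torus and $T$. We match the meridian of $\mathcal K_k$ with the $x_1$-circle, and the $S^1$ factor with the $x_2$-circle. This is knot surgery as in \cite{FS1}. Then blow up one point of $V$ away from $\Lambda\cup T$, and call the result
\[
Z_k=\bigl(V\#_T(S^1\times M_k)\bigr)\#\CPb .
\]
The torus $L=S^1\times\gamma\subset Z_0$ is Lagrangian and misses $\Lambda$. The smooth pair $(Z_k,\Lambda)$ is obtained from $(Z_0,\Lambda)$ by a Luttinger surgery on $L$ in the direction $\gamma$ (cf.\ \cite{ADK}). The core torus $L_k\subset Z_k$ of this surgery is the product of $S^1$ with a curve on a Seifert surface of $\mathcal K_k$. Hence $L_k$ is nullhomologous.

\begin{lem}\label{lem:G}
Let $G_k=\pi_1(Z_k\setminus\Lambda)$.
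\begin{enumerate}
\item The abelianization of $G_k$ is $\Z/4$, generated by $\mu$. Moreover, $G_k/\ncl{\mu^2}\cong\Z/2$.
\item Let $H_k$ be the subgroup of index two in $G_k$. Then $[H_k,H_k]$ has finite abelianization, whose order tends to infinity with $k$.
\end{enumerate}
\end{lem}

This proof is also given in Section~\ref{sec:appendix}. The third block is an elliptic surface.

\begin{lem}\label{lem:R}
Let $2\leq h\leq d$. There is an elliptic surface $R$ over a curve of genus $h$, with a section $B'$ of square $-d$, such that $K_R+B'$ is ample and the projection induces an isomorphism $\pi_1(R\setminus B')\cong\pi_1(B')$.
\end{lem}

\begin{proof}
Take a line bundle $\mathcal L$ of degree $d$ on a curve of genus $h$. Both $\mathcal L^4$ and $\mathcal L^6$ are very ample. Let $R$ be the Weierstrass fibration $y^2=x^3+g_2x+g_3$, where $g_2\in H^0(\mathcal L^4)$ and $g_3\in H^0(\mathcal L^6)$ are generic subject to having one common simple zero. Then $R$ is smooth, all its fibers are irreducible, and one fiber is cuspidal. The zero section $B'$ has square $-d$.

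Let $f$ be the fiber class. Numerically, $K_R+B'=B'+(2h-2+d)f$. This class has positive square. It has degree $2h-2$ on $B'$, degree $1$ on each fiber, and positive degree on every other curve. So it is ample by the Nakai--Moishezon criterion.

There are no multiple fibers, so the kernel of the surjection $\pi_1(R\setminus B')\to\pi_1(B')$ is the image of the fundamental group of a smooth punctured fiber \cite[Lemma 1.5]{No}. A punctured fiber near the cuspidal one retracts onto the Milnor fiber of the cusp. That Milnor fiber lies in a ball which misses $B'$. Hence the kernel is trivial.
\end{proof}

\section{Construction of the manifolds $Y_k$}
\label{sec:Y}

In this section we make all the $Z_k$ canonically polarized by one modification that does not depend on $k$. We use the following theorem of Auroux, Gayet and Mohsen \cite{AGM}, which extends that of Donaldson \cite{Do}. Let $(Z,\omega)$ be a closed symplectic $4$-manifold with $[\omega]$ integral, and fix a compatible almost complex structure and a compact Lagrangian submanifold. Then for arbitrarily large $N$, the class $N[\omega]$ is represented by a connected symplectic surface that misses the Lagrangian submanifold. The tangent planes of this surface are within $O(N^{-1/2})$ of complex lines.

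Let $\omega$ be the symplectic form of $Z_0$. A real cohomology class that vanishes on $[\Lambda]$ and $[L]$ is represented by a closed form that vanishes near $\Lambda\cup L$. Such classes form a rational subspace, which contains $[\omega]$ and $K_{Z_0}$. So after a small perturbation and a rescaling, we may assume that $[\omega]$ is integral, while $\Lambda$ and $L$ remain Lagrangian. We may also fix a closed form $\xi$ that represents $K_{Z_0}$ and vanishes near $\Lambda\cup L$.

Take $N$ large, and let $B\subset Z_0\setminus(\Lambda\cup L)$ be a surface in the class $N[\omega]$ given by the theorem above. Put
\[
\omega_0=N\omega+\xi .
\]
For large $N$, the form $\omega_0$ is symplectic, it has the same canonical class as $\omega$, and $B$ is $\omega_0$-symplectic. Let $d=B^2$ and let $h$ be the genus of $B$. Since $d$ grows like $N^2$ and $2h-2=d+O(N)$, we may assume that $2\leq h\leq d$. From now on $N$ and $B$ are fixed.

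Near $\Lambda\cup L$ we have $\omega_0=N\omega$. So both surfaces are $\omega_0$-Lagrangian, and the Lagrangian framing of $L$ is unchanged. Perform the Luttinger surgeries of Section~\ref{sec:blocks} with respect to $\omega_0$, in a tubular neighborhood $\nu L$ that misses $B\cup\Lambda$. We obtain symplectic forms $\omega_k$ on the $Z_k$, for which $B$ is symplectic and $\Lambda$ is Lagrangian.

\begin{lem}\label{lem:log}
For every $k$, we have $[\omega_k]=K_{Z_k}+B$.
\end{lem}

\begin{proof}
For $k=0$ this holds by definition. For general $k$, the difference of the two sides therefore vanishes on $Z_k\setminus\nu L_k=Z_0\setminus\nu L$. So it is a real multiple of $[L_k]$, which is zero.
\end{proof}

Let $R$ be the surface of Lemma~\ref{lem:R}, with a K\"ahler form in the class $K_R+B'$. By the adjunction formula, $B$ and $B'$ both have area $2h-2$. Their squares are opposite. So we can form the symplectic sum
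\[
Y_k=Z_k\#_{B=B'}R .
\]
The surface $\Lambda$ is still Lagrangian in $Y_k$.

\begin{lem}\label{lem:Y}
The manifold $Y_k$ is canonically polarized, and $\pi_1(Y_k\setminus\Lambda)=G_k$.
\end{lem}

\begin{proof}
Let $Q$ be the circle bundle along which $Z_k\setminus\nu B$ and $R\setminus\nu B'$ are glued. Its Euler number is nonzero, so $H^1(Q;\R)=H^1(B';\R)$. Every class in this group extends over $R\setminus\nu B'$, by pulling back along the elliptic fibration. By the Mayer--Vietoris sequence, the restriction map
\[
H^2(Y_k;\R)\longrightarrow H^2(Z_k\setminus\nu B;\R)\oplus H^2(R\setminus\nu B';\R)
\]
is injective. The classes $B$ and $B'$ vanish on the respective complements. By Lemma~\ref{lem:log} and the choice of form on $R$, the symplectic class and the canonical class of $Y_k$ have the same image under this map. So they are equal.

By Lemma~\ref{lem:R}, the map $\pi_1(Q)\to\pi_1(R\setminus\nu B')$ is onto, and its kernel is generated by the circle fiber. Gluing in $R\setminus\nu B'$ thus has the same effect on fundamental groups as gluing in $\nu B$. Hence $\pi_1(Y_k\setminus\Lambda)=\pi_1(Z_k\setminus\Lambda)$.
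\end{proof}

\section{Construction of the manifolds $X_k$}
\label{sec:X}

Let $\pi:X_k\to Y_k$ be the double cover branched along $\Lambda$ that corresponds to $H_k\subset G_k$. Let $C=\pi^{-1}(\Lambda)$.

\begin{lem}\label{lem:top}
We have $\pi_1(X_k\setminus C)=H_k$ and $\pi_1(X_k)=1$. All the $X_k$ are homeomorphic to one manifold $m\CP\#n\CPb$.
\end{lem}

\begin{proof}
The first claim follows from Lemma~\ref{lem:Y}. The meridian of $C$ is $\mu^2$. It has the same normal closure in $H_k$ as in $G_k$, because $G_k=H_k\cup\mu H_k$. By Lemma~\ref{lem:G}(1), this normal closure is all of $H_k$. So $\pi_1(X_k)=1$.

Luttinger surgery preserves $e$ and $\sigma$, so $e(Y_k)$ and $\sigma(Y_k)$ do not depend on $k$. The same is true of
\[
e(X_k)=2e(Y_k)+64,\qquad \sigma(X_k)=2\sigma(Y_k)-32 .
\]
Make the exceptional sphere of $Z_k$ transverse to $B$. Remove its intersection with $\nu B$, and cap the resulting boundary circles with punctured fibers of $R$. This gives a surface of square $-1$ in $Y_k\setminus\Lambda$. Its fundamental group is normally generated by loops in the punctured fibers, which are trivial in $G_k$. So the surface lifts to $X_k$, and the intersection form of $X_k$ is odd. The form is also indefinite, since $C^2=32$. Freedman's theorem \cite{Fr} now gives the last claim.
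\end{proof}

Next we define a symplectic form on $X_k$. Choose a complex structure on $\Lambda$. By Weinstein's theorem, a neighborhood of $\Lambda$ in $Y_k$ is identified with a neighborhood of the zero section in the holomorphic cotangent bundle of $\Lambda$. The symplectic form becomes the real part of the canonical holomorphic $2$-form. Over this neighborhood, $\pi$ is the squaring map from a square root $\theta$ of the cotangent bundle. Thus a neighborhood of $C$ in $X_k$ is a neighborhood of the zero section in a holomorphic line bundle $\theta$ of degree $32$.

Let $\alpha$ be the pullback to $X_k$ of the symplectic form of $Y_k$. It is closed, and it is nondegenerate away from $C$. In a local coordinate $w$ on $C$ and a suitable fiber coordinate $z$,
\begin{equation}\label{eq:alpha}
\alpha=\operatorname{Re}\,(2z\,dz\wedge dw).
\end{equation}
In particular, $\alpha$ vanishes exactly to first order along $C$, and $[\alpha]\cdot C=0$.

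Give $\theta$ a Hermitian metric whose Chern form $\Theta$ is positive, and put $\rho=\log|v|^2$ for $v\in\theta$. Choose $\rho_0$ so that $\{\rho\leq\rho_0\}$ lies in our neighborhood. Choose a smooth convex function $\psi$ that is a positive multiple of $e^\rho$ for $\rho\ll0$ and satisfies $\psi'=1$ for $\rho\geq\rho_0$. Define
\[
\eta=\Theta+\tfrac{i}{2\pi}\partial\bar\partial\,\psi(\rho).
\]
Away from $C$, this equals
\[
(1-\psi'(\rho))\,\Theta+\psi''(\rho)\,\tfrac{i}{2\pi}\,\partial\rho\wedge\bar\partial\rho .
\]
So $\eta$ is a smooth closed semipositive $(1,1)$-form, supported in $\{\rho\leq\rho_0\}$ and K\"ahler near $C$. Its integral over a fiber is $1$. Extended by zero, it represents the class of $C$.

\begin{lem}\label{lem:form}
The form $\Omega_t=\alpha+t\eta$ is symplectic for every $t>0$, and $(X_k,\Omega_1)$ is canonically polarized. Moreover, $C^2=K_{X_k}\cdot C=32$.
\end{lem}

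\begin{proof}
On the support of $\eta$, the form $\alpha$ has type $(2,0)+(0,2)$. So $\alpha\wedge\eta=0$, and $\Omega_t^2=\alpha^2+t^2\eta^2$. Both terms are nonnegative. The first is positive away from $C$, and the second is positive along $C$. Hence $\Omega_t$ is symplectic, and $C$ is a symplectic surface.

Outside a tubular neighborhood of $C$, the form $\Omega_t$ is pulled back from $Y_k$. So $K_{X_k}=\pi^*K_{Y_k}+sC$ for some $s\in\R$. By Lemma~\ref{lem:Y}, we have $\pi^*K_{Y_k}=[\alpha]$. The adjunction formula for $C$ now reads $64=32s+32$. Therefore $s=1$, so $K_{X_k}=[\alpha]+C=[\Omega_1]$ and $K_{X_k}\cdot C=32$.
\end{proof}

\begin{lem}\label{lem:unique}
For small $t>0$, there is an $\Omega_t$-tame almost complex structure $J$ on $X_k$ for which $C$ is a regular $J$-curve, and $C$ is the only stable curve of genus $33$ in its homology class.
\end{lem}

\begin{proof}
Let $U$ be a small closed neighborhood of $C$ on which $\eta$ is K\"ahler. For the K\"ahler metric of $\eta$, the forms $\alpha$ and $\eta$ are self-dual and orthogonal. Extend this metric over $X_k$ so that $\alpha$ remains self-dual. This is possible because $\alpha$ is nondegenerate away from $C$.

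Let $\chi\geq0$ be a function supported in the interior of $U$ and equal to $1$ near $C$. The self-dual form $\beta=\alpha+\chi\eta$ vanishes nowhere. Let $J$ be the orthogonal almost complex structure that it defines. Every self-dual form $\zeta$ then satisfies
\[
\zeta(v,Jv)=\frac{\langle\zeta,\beta\rangle}{\sqrt2\,|\beta|}\,|v|^2 .
\]
In particular,
\begin{equation}\label{eq:pos}
\alpha(v,Jv)=\frac{|\alpha|^2}{\sqrt2\,|\beta|}\,|v|^2 .
\end{equation}
Also, $\eta(v,Jv)$ is nonnegative on $U$, and it is positive near $C$ for $v\neq0$. So $\Omega_t$ tames $J$ on $U$ for all $t>0$. On the closure of $X_k\setminus U$, the form $\alpha$ tames $J$, and hence so does $\Omega_t$ for small $t$. Along $C$ we have $\beta=\eta$, so $C$ is $J$-holomorphic.

The integral of $\alpha$ over a stable curve in the class of $C$ is zero. By (\ref{eq:pos}), every nonconstant component of such a curve maps into $C$. The total degree over $C$ is one. If the curve has genus $33$, it is therefore $C$ itself.

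It remains to prove regularity. The index of $C$ is zero, so it suffices to show that the linearized normal Cauchy--Riemann operator is injective. Let $s$ lie in its kernel, and let $C_\epsilon$ be the graph of $\epsilon s$. The tangent planes of $C_\epsilon$ are $J$-invariant up to an error $O(\epsilon^2)$. By (\ref{eq:alpha}), the norm of $\alpha$ along $C_\epsilon$ is bounded above and below by positive multiples of $\epsilon|s|$. So (\ref{eq:pos}) gives a constant $\delta>0$ such that
\[
0=\int_{C_\epsilon}\alpha\ \geq\ \delta\,\epsilon^2\int_C|s|^2-O(\epsilon^3).
\]
Letting $\epsilon\to0$, we find that $s=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas \ref{lem:top} and \ref{lem:form}, the manifolds $(X_k,\Omega_1)$ are simply-connected, canonically polarized, and homeomorphic to $m\CP\#n\CPb$. The classes $[\alpha]$ and $C$ are orthogonal and have positive squares, so $b_2^+(X_k)>1$. A canonically polarized manifold is minimal, so $X_k$ is irreducible by \cite{Ko}.

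Lemmas \ref{lem:inv}, \ref{lem:compute}, \ref{lem:top} and \ref{lem:unique} show that
\[
H_k\in\mathcal G_{32}(X_k,\Omega_1).
\]
This set is a finite invariant of the deformation equivalence class. By Lemma~\ref{lem:G}(2), each isomorphism class of groups occurs among the $H_k$ for only finitely many $k$. Hence each deformation equivalence class contains only finitely many of the $X_k$. An infinite subsequence of them has all the required properties.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
If (1) fails, then infinitely many members of the family are orientation-preservingly diffeomorphic to one manifold $X$. Pull their forms back to $X$. Since $b_2^+(X)>1$, the canonical class of each form is a Seiberg--Witten basic class \cite{Ta1}, and there are only finitely many basic classes \cite{Wi}. So infinitely many of the forms have the same canonical class. Being canonically polarized, they are also cohomologous.
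\end{proof}

\section{Appendix}
\label{sec:appendix}

Here we supply the two proofs that were postponed in Section~\ref{sec:blocks}.

\subsection*{Proof of Lemma~\ref{lem:V}}

The surface $V$ is simply-connected, and $\Lambda$ is a smooth connected complex curve of positive square. By Nori's theorem \cite[Proposition 3.27]{No}, the group $\pi_1(V\setminus\Lambda)$ is abelian. It is therefore cyclic, generated by $\mu$, and its order is the divisibility of $[\Lambda]$.

The class $[\Lambda]$ is divisible by $4$, being the pullback of a class of bidegree $(4,4)$. Let $\Sigma\subset V$ be the strict transform of the image of $\mathcal E\times\{0\}$. The map $p$ sends $\Sigma$ isomorphically onto $P\times\{0\}$. So $\Sigma$ meets $\Lambda$ transversely in four points, one near each $u_i$. Hence the divisibility is exactly $4$.

The torus $\{x_1=x_2=0\}$ descends to a $2$-sphere in $(\mathcal E\times\mathcal E)/\pm1$, which passes through four singular points. This sphere meets $T$ transversely in one point. It lies over $b\times b$, so it misses $\Lambda$. In $V$ it becomes a sphere with four holes, whose boundary circles lie in exceptional curves. The exceptional curves are simply-connected and miss $\Lambda\cup T$. Thus the meridian of $T$ is trivial in $V\setminus(\Lambda\cup T)$. It follows that removing $T$ does not change the group $\pi_1(V\setminus\Lambda)$, and that the choice of push-off does not matter.

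Move the $x_1$-circle $\{y_1=1/4,\ z_2=i/4\}$ by sliding $z_2$ along the imaginary axis to $0$. This homotopy lies over $a\times b$, so it misses $\Lambda$. It ends at the circle $a\subset\Sigma$. That circle bounds the disk $P_0\subset\Sigma$, which meets $\Lambda$ positively in two points. So the $x_1$-circle represents $\mu^{\pm2}=\mu^2$. The same argument applies to the $x_2$-circle. There the disk $P_0$ contains none of the $v_j$, so the $x_2$-circle is trivial. \qed

\subsection*{Proof of Lemma~\ref{lem:G}}

Let $\hat F$ be the closed fiber of $M_k$. Then $\pi_1(M_k)=\pi_1(\hat F)\rtimes\Z$, where the meridian of $\mathcal K_k$ generates $\Z$ and acts by $\phi_k$. By Lemma~\ref{lem:V}, the gluing kills the $S^1$ factor and the longitude of $\mathcal K_k$, and it identifies the meridian of $\mathcal K_k$ with $\mu^2$. The Seifert--Van Kampen theorem gives
\[
G_k=\bigl\langle\,\pi_1(\hat F),\ \mu\ \bigm|\ \mu^4=1,\ \ \mu^2x\mu^{-2}=\phi_k(x)\ \text{ for }x\in\pi_1(\hat F)\,\bigr\rangle .
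\]
A knot group is normally generated by a meridian, so $G_k/\ncl{\mu^2}\cong\Z/2$. Since $\phi_k-1$ is invertible on $H_1(\hat F;\Z)$, the abelianization of $G_k$ is $\Z/4$. This proves (1).

Let $N_k$ be the quotient of $\pi_1(\hat F)$ by the relations $\phi_k^2(x)=x$. The presentation above says that
\[
G_k=(\Z/4)*_{\Z/2}(N_k\rtimes\Z/2).
\]
The kernel of $G_k\to\Z/4$ is the free product $N_k*\mu N_k\mu^{-1}$. So $H_k$ is the semidirect product of this kernel with $\langle\mu^2\rangle$, and $\mu^2$ acts on each free factor by $\phi_k$. Using again that $\phi_k-1$ is invertible on homology, we get
\[
[H_k,H_k]\cong N_k*N_k,\qquad
|H_1(N_k;\Z)|=|\det(\phi_k^2-1)|=|\det(\phi_k+1)|.
\]
This last number is the determinant of $\mathcal K_k$, which is odd and hence nonzero. It remains to show that it tends to infinity.

On homology, $\tau_\gamma^k(x)=x+k\langle x,\gamma\rangle\gamma$ for a suitable sign convention. So $1+\phi_k$ is a rank one perturbation of $1+\phi_0$, and
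\[
\det(1+\phi_k)=\det(1+\phi_0)\,\bigl(1+k\,\langle\phi_0(1+\phi_0)^{-1}\gamma,\gamma\rangle\bigr).
\]
The matrix of $\phi_0$ is the direct sum of matrices $A_1,A_2\in SL_2(\Z)$ of traces $1$ and $3$. We have $\det(1+A_j)=2+\operatorname{tr}A_j$, and the Cayley--Hamilton theorem gives
\[
A_j(1+A_j)^{-1}=\frac{1+A_j}{2+\operatorname{tr}A_j}.
\]
Each $A_j$ is a product of two twists, one along $\gamma_j$ and one along a curve that meets $\gamma_j$ once. So $\langle A_j\gamma_j,\gamma_j\rangle=\pm1$. Since $[\gamma]=\pm[\gamma_1]\pm[\gamma_2]$, we obtain
\[
\det(1+\phi_k)=15\,\bigl(1+k(\pm\tfrac13\pm\tfrac15)\bigr),
\]
with signs that do not depend on $k$. The coefficient of $k$ is nonzero, which proves (2). \qed

\end{document}
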